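# The isomorphism problem for quantized nilpotent Slodowy slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the filtered quantizations of all nilpotent Slodowy slices in simple Lie algebras up to isomorphism of abstract ℂ-algebras. Outside the Lehn–Namikawa–Sorger exceptions, a central quotient of a finite W-algebra determines the Lie algebra, the nilpotent orbit and the central character. This includes the minimal primitive quotients of U(𝔤) and the quantized Kleinian singularities of type E. We also determine exactly when a finite W-algebra is a universal equivariant quantization. In particular, we prove the remaining case of a conjecture of Ambrosio, Carnovale, Esposito and Topley.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with Cartan subalgebra $\mathfrak h$ and Weyl group $W$. Let $\mathbb O$ be a **non-regular** nilpotent orbit and let $e\in\mathbb O$. Write $S\subset\mathfrak g^*$ for the Slodowy slice, $\mathcal N$ for the nilpotent cone, and $X=S\cap\mathcal N$. (For the regular orbit, $X$ would be a point.)

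The finite W-algebra $U(\mathfrak g,e)$ has centre $Z(\mathfrak g)=\mathbb C[\mathfrak h^*/W]$. We let $\lambda\in\mathfrak h^*$ denote the central character of the Verma module of highest weight $\lambda-\rho$. The central quotient $U(\mathfrak g,e)^\lambda$, with its Kazhdan filtration, is a filtered quantization of $X$.

Call $(\mathfrak g,\mathbb O)$ **standard** if it is not in the left column below. The right column defines the **partner** $(\bar{\mathfrak g},\bar{\mathbb O})$, which is standard. A standard pair is its own partner. Bars always refer to the partner.

| $(\mathfrak g,\mathbb O)$ | partner |
|---|---|
| $B_n$ ($n\ge3$), subregular | $A_{2n-1}$, subregular |
| $C_n$ ($n\ge2$), Jordan type $[a,2n-a]$ | $D_{n+1}$, type $[a+1,2n-a+1]$ |
| $F_4$, subregular | $E_6$, subregular |
| $G_2$, subregular | $D_4$, subregular |
| $G_2$, dimension 8 | $C_3$, type $[4,1,1]$ |

### Previous results

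1. **Universality.** The slice $S$ is the universal Poisson deformation of $X$ exactly for standard pairs [LNS, Theorems 1.2, 1.3]. Ambrosio, Carnovale, Esposito and Topley proved that $U(\mathfrak g,e)$ is the universal filtered quantization for the same pairs. Every filtered quantization of $X$ is then some $U(\mathfrak g,e)^\lambda$ [ACET, Theorem 1.2].

2. **Partners.** There is a graded Poisson isomorphism $X\cong\bar X$ for every pair. See [Sl], [LNS], [Na, Example 11] and [AT, Theorem 1.1].

3. **Equivariant universality.** For the subregular orbits in $B_n$, $C_{2n}$ and $F_4$, the algebra $U(\mathfrak g,e)$ is a universal equivariant quantization [ACET, Theorem 1.3]. The same statement is conjectured there for all non-simply-laced types. Ambrosio and Topley [AT] proved it in type C for all orbits with two even blocks. This leaves the conjecture in type $G_2$.

4. **Isomorphisms.** The problem of deciding which quantizations are isomorphic as algebras was solved for $\mathfrak{sl}_2$ by Dixmier [Di]. It was solved for Kleinian singularities of type A by Bavula and Jordan [BJ], and of type D by Levy [Le] and Boddington [Bo]. Type E is left open in [Ca]. In general, Losev [Lo, §3.7] showed that *filtered* isomorphisms come from graded Poisson automorphisms. Tikaradze [Ti] solved the related Morita problem for rank one symplectic reflection algebras.

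To my knowledge, the isomorphism problem has not previously been solved in type E, or for the slices of dimension greater than two.

### New results

**Theorem A.** *Let $(\mathfrak g,\mathbb O)$ and $(\mathfrak g',\mathbb O')$ be standard pairs, and let $\lambda,\lambda'$ be arbitrary central characters. The following are equivalent.*

1. *$U(\mathfrak g,e)^\lambda\cong U(\mathfrak g',e')^{\lambda'}$ as $\mathbb C$-algebras.*
2. *They are isomorphic as filtered algebras.*
3. *Some Lie algebra isomorphism $\mathfrak g\to\mathfrak g'$ carries $\mathbb O$ to $\mathbb O'$ and $W\lambda$ to $W'\lambda'$.*

Let $\operatorname{Out}(\mathfrak g,\mathbb O)$ be the stabilizer of $\mathbb O$ in $\operatorname{Out}(\mathfrak g)$.

**Corollary B.**

1. *For every pair, the filtered quantizations of $X$, up to algebra isomorphism, are parametrized by $(\bar{\mathfrak h}^*/\bar W)/\operatorname{Out}(\bar{\mathfrak g},\bar{\mathbb O})$. Slices with non-isomorphic partners have no quantization in common.*
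2. *$U(\mathfrak g)^\lambda\cong U(\mathfrak g)^{\lambda'}$ if and only if an automorphism of the root system carries $\lambda$ to $\lambda'$. The same criterion holds for the quantizations of every Kleinian singularity.*
3. *For any non-regular $e,e'$, we have $U(\mathfrak g,e)\cong U(\mathfrak g',e')$ as algebras if and only if $(\mathfrak g,\mathbb O)\cong(\mathfrak g',\mathbb O')$.*

Let $\operatorname{PAut}(X)$ be the group of graded Poisson automorphisms of $X$. We use universal $\Gamma$-deformations and $\Gamma$-quantizations in the sense of [ACET].

**Theorem C.** *Let $(\mathfrak g,\mathbb O)$ be any pair, and fix a graded Poisson isomorphism $X\cong\bar X$. Then $\operatorname{PAut}(X)$ acts on the universal base $\bar{\mathfrak h}^*/\bar W$ through a surjection*
$$\operatorname{out}:\operatorname{PAut}(X)\to\operatorname{Out}(\bar{\mathfrak g},\bar{\mathbb O}).$$
*For reductive $\Gamma\subset\operatorname{PAut}(X)$, the algebra $U(\mathfrak g,e)$ is a universal $\Gamma$-quantization exactly under the condition below. The same condition characterizes when $\mathbb C[S]$ is a universal $\Gamma$-deformation.*

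| pair | condition |
|---|---|
| standard | $\operatorname{out}(\Gamma)=1$ |
| $B_n$ or $F_4$ subregular; $C_n$ with two even blocks | $\operatorname{out}(\Gamma)=\Gamma_0\cong\mathbb Z/2$ |
| $G_2$ subregular | $\operatorname{out}(\Gamma)=\mathbb Z/3$ or $\mathfrak S_3$ |
| $C_n$, type $[n,n]$, $n\geq3$ odd; $G_2$, dimension 8 | never |

*Here $\Gamma_0=\operatorname{Out}(\bar{\mathfrak g})$, except in type $C_3$, where it is a subgroup of order two determined by the chosen isomorphism. In each of the first three rows such a $\Gamma$ exists.*

The third row completes the proof of the conjecture of [ACET].

To prove Theorem A, we reduce an isomorphism modulo a prime at which all parameters lie in $\mathbb F_p$. The centre of the reduced algebra recovers $X$, and $X$ recovers $(\mathfrak g,\mathbb O)$. Near a subregular point, a matrix ring over the reduced algebra is the endomorphism ring of a rigid vector bundle, whose slope recovers $\lambda$. Specialization to $\mathbb F_p$, and the use of symmetries of the McKay graph after reduction, also appear in [Ti].

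## 2. Geometry of the slice

### 2.1. Standard facts

Let $G$ be the simply connected group of $\mathfrak g$, with simple roots $\Delta$, weight lattice $P$ and flag variety $\mathcal B$. For $\kappa\in P$, let $L_\kappa$ be the corresponding line bundle on $\mathcal B$, ample when $\kappa$ is regular dominant. We use the same symbol for its pullbacks.

Let $\pi:T^*\mathcal B\to\mathcal N$ be the Springer map, and let $\chi\in S$ correspond to $e$. Put $Y=\pi^{-1}(S)$ and $\dim X=2b$. For (G1)–(G3), see [Sl], [Ja] and [P1, §5].

**(G1)** The action map $G\times S\to\mathfrak g^*$ is smooth. The variety $X$ is irreducible and normal, and $Y\to X$ is a projective resolution. Suppose the orbit of $x\in X$ has codimension $2c$ in $\mathcal N$. Then it meets $X$ in codimension $2c$, and $\pi^{-1}(x)$ has pure dimension $c$. We have $c<b$ unless $x=\chi$. Only the regular and subregular orbits have $c\le1$, and both meet $X$.

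**(G2)** For $\alpha\in\Delta$, an *$\alpha$-line* is a fibre of $\mathcal B\to G/P_\alpha$, where $P_\alpha$ is the minimal parabolic. Let $D_\alpha\subset Y$ be the locus of covectors vanishing along the $\alpha$-line through their base point. It is a nonempty smooth divisor with $\mathcal O(D_\alpha)=L_{-\alpha}$. These divisors have no common components, and their union is the exceptional locus. A point of $\pi^{-1}(x)$ lies in $D_\alpha$ exactly when the $\alpha$-line through it lies in $\pi^{-1}(x)$.

**(G3)** For subregular $x$, the fibre $\pi^{-1}(x)$ is a Dynkin curve. Its components $C_i$ ($i\in I$) are lines; say $C_i$ is a $t(i)$-line. Its dual graph $\hat\Delta$ is the Dynkin diagram of $\mathfrak g$ if $\mathfrak g$ is simply laced. For $B_n,C_n,F_4,G_2$ it is $A_{2n-1},D_{n+1},E_6,D_4$, respectively. The map $t:I\to\Delta$ is the quotient by the folding group $\Gamma_0\subset\operatorname{Aut}\hat\Delta$, which is trivial, $\mathbb Z/2$, or (for $G_2$) $\mathfrak S_3$.

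Let $\hat\Phi$, $\hat W$ and $\hat P=\mathbb Z^I\subset\hat{\mathfrak h}^*$ be the root system, Weyl group and weight lattice of $\hat\Delta$. Put
$$\hat\lambda=(\langle\lambda,t(i)^\vee\rangle)_{i\in I}.$$
This identifies $\mathfrak h^*$ with $(\hat{\mathfrak h}^*)^{\Gamma_0}$ and $W$ with $\hat W^{\Gamma_0}$. By [Sl, §8.8], it induces a graded isomorphism
$$j_0:\mathfrak h^*/W\xrightarrow{\sim}(\hat{\mathfrak h}^*/\hat W)^{\Gamma_0}.\tag{1}$$
Let $\delta_i$ be the coefficients of the highest root of $\hat\Phi$. Inspection of the four foldings shows that
$$\textstyle\sum_i\delta_i\,t(i)^\vee\ \text{ is the highest coroot of }\mathfrak g.\tag{2}$$

**(G4)** *For a standard pair, each $D_\alpha$ is irreducible.* Indeed, $H^2(Y,\mathbb Q)=H^2(\pi^{-1}(\chi),\mathbb Q)$ has dimension $|\Delta|$ by [LNS, Theorem 1.3]. The classes of prime exceptional divisors are linearly independent by the negativity lemma. So there are at most $|\Delta|$ such divisors, and (G2) gives the claim.

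**(G5)** For a component $K$ of $\pi^{-1}(\chi)$, the intersection number $P_K(\kappa)=(c_1(L_\kappa)^b\cdot K)$ is a polynomial in $\kappa$. Let $\operatorname{Spr}(\mathbb O)\subset\mathbb C[\mathfrak h^*]$ be the span of these polynomials. It is the image of $H_{2b}(\pi^{-1}(\chi))$ in $H_{2b}(\mathcal B)$. This image is the irreducible Springer representation attached to $\mathbb O$ and the trivial local system [CG, §§3.6, 6.5]. Hence *$\operatorname{Spr}(\mathbb O)$ determines $\mathbb O$.*

Spread these varieties out over a sufficiently large finitely generated subring of $\mathbb C$. Then (G1)–(G4) hold in every geometric fibre. The polynomials $P_K$ are the same in every fibre, since the components $K$ spread out to flat families with geometrically integral fibres. For the rest of this section, we work over the ground field $k$ of such a fibre.

### 2.2. Transversal surfaces

Let $x\in X$ be subregular. Choose an affine subspace $T\subset S$ through $x$, complementary to the tangent space of $Gx\cap S$. It is cut out in $S$ by affine functions $y_1,\dots,y_{2b-2}$. Put
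$$R=\widehat{\mathcal O}_{X,x}/(y_1,\dots,y_{2b-2}),\qquad Z=Y\times_X\operatorname{Spec}R.\tag{3}$$

The map $G\times T\to\mathfrak g^*$ is smooth near $(1,x)$. Therefore $T\cap\mathcal N$ is a normal surface near $x$, and $\pi^{-1}(T)$ is a smooth surface near $\pi^{-1}(x)$. In particular, the $y_i$ form a regular sequence on $Y$ there, and the smooth surface has trivial canonical bundle by adjunction. Thus $R$ is a rational double point, and $Z$ is its minimal resolution, with exceptional curves $C_i$.

### 2.3. The variety $X$ determines a standard pair

Primes denote the data attached to a second pair.

**Proposition 2.1.** *Let $\psi:X\to X'$ be any isomorphism of varieties.*

1. *There is an open set $\Omega\subset X$, containing a subregular point $x$, over which $\psi$ lifts to an isomorphism $\tilde\psi$ of the resolutions. The point $\psi(x)$ is subregular. Hence $\tilde\psi(C_i)=C'_{\sigma(i)}$ for a diagram isomorphism $\sigma:\hat\Delta\to\hat\Delta'$.*
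2. *If both pairs are standard, then $t'\sigma=\tau t$ for an isomorphism $\tau:\Delta\to\Delta'$ of Dynkin diagrams. An isomorphism of the complex Lie algebras inducing $\tau$ carries $\mathbb O$ to $\mathbb O'$.*

*Proof.* (1) Let $\mathcal N^\circ$ be the union of the regular and subregular orbits, and let $X^\circ=X\cap\mathcal N^\circ$. The minimal resolution of a rational double point is obtained by repeatedly blowing up the reduced singular locus [Li]. This procedure commutes with smooth base change.

For a small neighbourhood $\Sigma$ of the singular point of a transversal surface, $G\times\Sigma\to\mathcal N^\circ$ is smooth and surjective. So the procedure gives the Springer resolution over $\mathcal N^\circ$. Since $G\times X^\circ\to\mathcal N^\circ$ is smooth, it also gives $\pi^{-1}(X^\circ)\to X^\circ$.

The procedure is intrinsic, so $\psi$ lifts over $\Omega=X^\circ\cap\psi^{-1}(X'^\circ)$. The complement of $\Omega$ has codimension at least 4, so $\Omega$ contains a subregular point $x$. Its image is a singular point of $X'^\circ$, hence subregular.

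(2) Over an orbit of codimension $2c$, the set $\pi^{-1}(X\setminus\Omega)$ has codimension at least $\max(4,2c)-c\ge2$ in $Y$. The same holds on the primed side, so $\tilde\psi$ is an isomorphism in codimension one. By (G4), it matches $D_\alpha$ with $D'_{\tau\alpha}$ for some bijection $\tau:\Delta\to\Delta'$. Extend $\tau$ linearly. Then, over $\Omega$,
$$\tilde\psi^*L'_{\tau\kappa}\cong L_\kappa\qquad(\kappa\in\mathbb Z\Delta).\tag{4}$$

We have $C_i\subset D_\alpha$ if and only if $\alpha=t(i)$. Indeed, an inclusion with $\alpha\neq t(i)$ would put infinitely many $\alpha$-lines in the curve $\pi^{-1}(x)$. Hence $t'\sigma=\tau t$. Taking degrees on the $C_i$ in (4) gives
$$\langle\tau\beta,(\tau\alpha)^\vee\rangle=\langle\beta,\alpha^\vee\rangle\qquad(\alpha,\beta\in\Delta).$$
So $\tau$ is an isomorphism of Dynkin diagrams.

Now $Y=\operatorname{Proj}\bigoplus_{m\ge0}H^0(Y,L_{2m\rho})$, and sections extend across codimension two. By (4), $\tilde\psi$ therefore extends to an isomorphism $Y\to Y'$, and (4) holds globally.

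By (G1), the complete irreducible $b$-dimensional subvarieties of $Y$ are exactly the components $K$ of $\pi^{-1}(\chi)$. So $\tilde\psi$ matches them with the components of $\pi'^{-1}(\chi')$, and $P_{\tilde\psi K}(\tau\kappa)=P_K(\kappa)$. Thus $\tau$ carries $\operatorname{Spr}(\mathbb O)$ to $\operatorname{Spr}(\mathbb O')$. Apply (G5). ∎

## 3. Rigid bundles on a resolved double point

Let $Z\to\operatorname{Spec}R$ be as in (3). Put $I_0=I\sqcup\{0\}$ and $\delta_0=1$. Call a vector bundle $E$ on $Z$ **rigid** if $H^1(Z,\mathcal End\,E)=0$. Define
$$\mu_i(E)=\frac{\deg(E|_{C_i})}{\operatorname{rk}E}\quad(i\in I),\qquad\mu_0(E)=1-\sum_{i\in I}\delta_i\mu_i(E).$$
The **slope** of $E$ is $\mu(E)=(\mu_i(E))_{i\in I}\in\hat P\otimes\mathbb Q$.

We use the following form of the geometric McKay correspondence, which is valid in positive characteristic.

- Degrees on the $C_i$ identify $\operatorname{Pic}Z$ with $\hat P$, and $\operatorname{Cl}(R)$ with $\hat P/\mathbb Z\hat\Phi$ [Li].
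- There are bundles $\mathcal V_i$ ($i\in I_0$) of rank $\delta_i$, with $\mathcal V_0=\mathcal O$. The degree of $\mathcal V_i$ on $C_j$ is 1 if $i=j$ and 0 otherwise. The modules $V_i=H^0(\mathcal V_i)$ are precisely the indecomposable reflexive $R$-modules [AV].
- The sum $\bigoplus_i\mathcal V_i$ is rigid [VdB, §3.5].
- With this labelling, the Auslander–Reiten graph of reflexive $R$-modules is the extended Dynkin diagram on $I_0$ [AR].

**Lemma 3.1.** *Rigid bundles $E,E'$ with the same rank and slope are isomorphic.*

*Proof.* Twist both by an ample line bundle so that they are globally generated, and let $r$ be their rank. For $r-1$ vectors in $k^r$, linear dependence is a codimension two condition. Hence $r-1$ general sections are independent along the exceptional curve, and therefore everywhere, by properness. The determinants of $E$ and $E'$ are the same line bundle $L$. So $E$ and $E'$ are extensions with classes $\epsilon,\epsilon'\in\operatorname{Ext}^1(L,\mathcal O^{r-1})$.

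Let $\mathcal E$ be the extension on $Z\times\mathbb A^1$ with class $(1-s)\epsilon+s\epsilon'$. The $R[s]$-module $J=H^1(\mathcal Hom(E,\mathcal E))$ is finitely generated, and there is an exact sequence
$$H^0(\mathcal Hom(E,\mathcal E))\to\operatorname{End}E\to J\xrightarrow{\,s\,}J\to H^1(\mathcal End\,E)=0.$$
A surjective endomorphism of a Noetherian module is injective. Thus $\mathrm{id}_E$ lifts to a map $u:E\to\mathcal E$ on $Z\times\mathbb A^1$.

The determinant $\det u\in R[s]$ takes the value 1 at $s=0$. Its value at $c\in k$ is therefore a unit for all but finitely many $c$. So $\mathcal E_c\cong E$ for almost all $c$. The same argument at $s=1$ gives $\mathcal E_c\cong E'$ for almost all $c$. ∎

**Proposition 3.2.** *Let $E,E'$ be rigid bundles with $\operatorname{End}E\cong\operatorname{End}E'$ as $R$-algebras. Let $p$ be a positive integer such that $p\mu_i(E)$ and $p\mu_i(E')$ are nonnegative integers for all $i\in I_0$. Then, for some $w\in\hat W$,*
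$$p\mu(E')\equiv w\,(p\mu(E))\pmod{p\hat P}.$$

*Proof.* The two bundles have the same rank $r$. By Lemma 3.1,
$$E\cong\bigoplus_{i\in I_0}\mathcal V_i^{\oplus r\mu_i(E)},$$
and similarly for $E'$.

On the punctured spectrum of $R$, the endomorphism algebras of $E$ and $E'$ are isomorphic. By Skolem–Noether, the bundles differ there by a line bundle. Thus $H^0(E')\cong(H^0(E)\otimes L)^{\vee\vee}$ for a reflexive module $L$ of rank one.

The functor $(-\otimes L)^{\vee\vee}$ is a rank-preserving autoequivalence of the category of reflexive modules. It therefore sends $V_i$ to $V_{\omega(i)}$, where $\omega$ is an automorphism of the extended Dynkin diagram. By Krull–Schmidt,
$$\mu_{\omega(i)}(E')=\mu_i(E)\qquad(i\in I_0).\tag{5}$$

Identify $\hat P$ with $\{v\in\mathbb Z^{I_0}:\sum\delta_iv_i=0\}$ by forgetting the coordinate $v_0$. The permutation $\omega$ acts on this lattice by an automorphism $w$. It permutes the columns of the extended Cartan matrix and the corresponding reflections, so $w\in\operatorname{Aut}\hat\Phi$.

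The class of $v$ in $\hat P/\mathbb Z\hat\Phi=\operatorname{Cl}(R)$ is $\sum v_i[\det V_i]$. Since
$$[\det V_{\omega(i)}]=[\det V_i]+\delta_i[L]\quad\text{and}\quad\textstyle\sum\delta_iv_i=0,$$
the automorphism $w$ acts trivially on $\hat P/\mathbb Z\hat\Phi$. Every nontrivial automorphism of an ADE diagram acts nontrivially on this quotient. Hence $w\in\hat W$.

Finally, let $\mathbf e_i$ be the coordinate vectors of $\mathbb Z^{I_0}$. The weight $p\mu(E)$ corresponds to $(p\mu_i(E))_{i\in I_0}-p\mathbf e_0$. By (5),
$$p\mu(E')-w(p\mu(E))=p(\mathbf e_{\omega(0)}-\mathbf e_0)\in p\hat P.\qquad∎$$

## 4. Reduction modulo $p$

Fix two pairs, not necessarily standard, and an algebra isomorphism
$$\varphi:U(\mathfrak g',e')^{\lambda'}\xrightarrow{\sim}U(\mathfrak g,e)^\lambda.$$

### 4.1. Choice of the prime

Recall the construction in [P1, GG]. There is a unipotent subgroup $M\subset G$ of dimension $d=\frac12\dim\mathbb O$, with Lie algebra $\mathfrak m$, such that
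$$U(\mathfrak g,e)=Q^M,\qquad Q=U(\mathfrak g)\otimes_{U(\mathfrak m)}\mathbb C_\chi.$$
The action map $M\times S\to\chi+\mathfrak m^\perp$ is an isomorphism. For the nonnegative Kazhdan filtration,
$$\operatorname{gr}Q=\mathbb C[M]\otimes\mathbb C[S],\qquad\operatorname{gr}U(\mathfrak g,e)=\mathbb C[S].$$
Choose PBW generators $\Theta_j$ whose symbols are coordinates on $S$, and polynomial generators $z_i$ of $Z(\mathfrak g)$.

Take a finitely generated subring $\Lambda\subset\mathbb C$ large enough that the following hold for both pairs.

**(a)** All the data above are defined over $\Lambda$, as are the coordinates of $\lambda$. The results of §2 hold in every geometric fibre. All primes below a sufficiently large bound are invertible.

**(b)** The ordered monomials in the $\Theta_j$ span a $\Lambda$-subalgebra $H_\Lambda\subset Q_\Lambda^M$, presented by the finitely many commutation relations among the $\Theta_j$. This is Premet's integral form [P2, §2].

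**(c)** The $z_i$ lie in $U(\mathfrak g_\Lambda)$ and map into $H_\Lambda$. Their Harish-Chandra images generate $\operatorname{Sym}(\mathfrak h_\Lambda)^W$.

**(d)** The map $\varphi$ comes from an isomorphism $A'_\Lambda\to A_\Lambda$, where $A_\Lambda=H_\Lambda/(z_i-\lambda(z_i))$. This can be arranged because both algebras are finitely presented.

**(e)** For each of the finitely many root system isomorphisms $u:\hat\Phi\to\hat\Phi'$ with $u\hat\lambda\ne\hat\lambda'$, some coordinate of $u\hat\lambda-\hat\lambda'$ is a unit of $\Lambda$.

There is a homomorphism $\Lambda\to\mathbb F_p$ for some prime $p$. Indeed, by the Nullstellensatz $\Lambda$ maps to the ring of integers of a number field with finitely many primes inverted. Infinitely many rational primes split completely in that field.

Fix such a homomorphism, put $k=\overline{\mathbb F}_p$, and base change to $k$. We obtain $A'_k\cong A_k$. The reduction of $\lambda$ lies in $P/pP$. Using the action of $W\ltimes p\mathbb Z\Delta$, choose $\nu\in P$ congruent to a $W$-conjugate of this reduction, with
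$$0\le\langle\nu,\gamma^\vee\rangle\le p\quad\text{for all positive roots }\gamma.\tag{6}$$
Choose $\nu'$ in the same way.

The varieties $\mathfrak g^*,\mathcal B,S,X,Y,M$ are now defined over $\mathbb F_p$, and we identify each with its Frobenius twist. The $p$-centre of $U(\mathfrak g_k)$ is then the image of the $k$-algebra map
$$\xi:k[\mathfrak g^*]\to U(\mathfrak g_k),\qquad\xi(y)=y^p-y^{[p]}\quad(y\in\mathfrak g_{\mathbb F_p}).$$
Put $U_k^\lambda=U(\mathfrak g_k)/(z_i-\lambda(z_i))$.

### 4.2. Restriction to the slice

The next lemma is a family version of Premet's Morita theorem; compare [GT, §9].

**Lemma 4.1.** $U_k^\lambda\otimes_{k[\mathfrak g^*]}k[S]\cong\operatorname{Mat}_{p^d}(A_k)$.

*Proof.* We have $H_k\subset Q_k^M$ and $\operatorname{gr}H_k=k[S]=(\operatorname{gr}Q_k)^M$. Hence $H_k=Q_k^M$.

For $y\in\mathfrak m_{\mathbb F_p}$ we have $y^{[p]}=0$. So the central element $\xi(y-\chi(y))=(y-\chi(y))^p$ kills $Q_k$. The $p$-centre therefore acts on $Q_k$ through $k[\chi+\mathfrak m^\perp]=k[M]\otimes k[S]$. Elements of the factor $k[S]$ are $M$-invariant, so they act as central elements of $H_k$.

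If $F\in\mathbb F_p[\chi+\mathfrak m^\perp]$ is Kazhdan homogeneous, then $\xi(F)\cdot1\in Q_k$ has symbol $F^p$. Passing to associated graded modules, we see that $H_k$ is free of rank $p^{\dim S}$ over $k[S]$. In the same way, $Q_k$ is free of rank $p^d$ as a right module over $k[M]\otimes H_k$.

Consequently $Q_S=Q_k\otimes_{k[\mathfrak g^*]}k[S]$ is free of rank $p^d$ over $H_k$. The left action gives a $k[S]$-algebra map
$$U(\mathfrak g_k)\otimes_{k[\mathfrak g^*]}k[S]\longrightarrow\operatorname{End}_{H_k}(Q_S)\cong\operatorname{Mat}_{p^d}(H_k).$$
Both sides are free of rank $p^{\dim\mathfrak g}$, because $\dim\mathfrak g=2d+\dim S$.

At a point $\eta\in S$, this map is the action of the reduced enveloping algebra on the corresponding quotient of $Q_k$. That quotient is a projective generator for every $\eta\in\chi+\mathfrak m^\perp$ [P2, Lemma 2.2(iii)], so it is faithful. (For $e=0$ this is trivial.) The map is thus bijective on every fibre, and hence an isomorphism. Now divide by the central elements $z_i-\lambda(z_i)$. ∎

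### 4.3. Localization

Let $\mathcal D_\nu$ be the sheaf of crystalline differential operators on $L_{\nu-\rho}$. Put $q=p^{\dim\mathcal B}$. We use these results of Bezrukavnikov, Mirković and Rumynin.

**(D1)** $\mathcal D_\nu$ is an Azumaya algebra of rank $q^2$ on $T^*\mathcal B$. Its restriction to the zero section is $\mathcal End(\mathrm{Fr}_*L_{\nu-\rho})$. The bimodule $\mathcal T_\nu=L_\nu\otimes_{\mathcal O_{\mathcal B}}\mathcal D_0$ gives an $\mathcal O_{T^*\mathcal B}$-linear Morita equivalence between $\mathcal D_0$ and $\mathcal D_\nu$ [BMR, §§2.2–2.3].

**(D2)** $\mathcal D_\nu$ has no higher cohomology, and $H^0(\mathcal D_\nu)=U_k^\lambda$, with the $p$-centre acting through $\pi^*$ [BMR, Proposition 3.4.1].

**(D3)** $\mathcal D_0$, which corresponds to the weight $-\rho$, is the pullback of an Azumaya algebra on $\mathcal N$ [BMR, Proposition 5.2.1].

We also need an elementary observation.

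**(K)** Suppose a vector bundle $\mathcal F$ has no higher cohomology, and a subscheme is cut out by a regular sequence of global functions. Then the restriction of $\mathcal F$ has no higher cohomology, and its sections are $H^0(\mathcal F)$ modulo those functions. Indeed, its cohomology is computed by the Koszul complex on $H^0(\mathcal F)$, which lies in nonpositive degrees.

By (G1), the equations of $S$ form a regular sequence on $T^*\mathcal B$. So (D2), (K) and Lemma 4.1 give
$$H^0(Y,\mathcal D_\nu)\cong\operatorname{Mat}_{p^d}(A_k),\qquad H^{>0}(Y,\mathcal D_\nu)=0.\tag{7}$$

**Lemma 4.2.** *The isomorphism (7) identifies the centre of $A_k$ with $k[X]$.*

*Proof.* Since $X$ is affine, global sections generate $\mathcal D_\nu|_Y$ where $\pi$ is an isomorphism. A central global section is therefore scalar on a dense open set, and hence everywhere. Finally, $H^0(Y,\mathcal O)=k[X]$ by normality. ∎

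**Lemma 4.3.** *In $\operatorname{Pic}(T^*\mathcal B)\otimes\mathbb Q=P\otimes\mathbb Q$, we have $c_1(\mathcal T_\nu)/\operatorname{rk}\mathcal T_\nu=\nu/p$.*

*Proof.* We may restrict to the zero section, where $\mathcal T_\nu$ becomes $\mathcal Hom(\mathrm{Fr}_*L_{-\rho},\mathrm{Fr}_*L_{\nu-\rho})$.

Filter $\mathrm{Fr}^*\mathrm{Fr}_*L_\kappa$ by powers of the ideal of the diagonal. The associated graded is $L_\kappa$ tensored with a bundle independent of $\kappa$. Since $\mathrm{Fr}^*$ multiplies first Chern classes by $p$, we get
$$c_1(\mathrm{Fr}_*L_\kappa)/q=\kappa/p+\text{constant}.$$
Subtract the values at $\kappa=\nu-\rho$ and $\kappa=-\rho$. ∎

## 5. Proofs of Theorem A and Corollary B

**Proposition 5.1.** *Suppose $U(\mathfrak g,e)^\lambda\cong U(\mathfrak g',e')^{\lambda'}$ for two arbitrary pairs. Then $\hat\lambda'\in\hat W'\sigma(\hat\lambda)$ for some diagram isomorphism $\sigma:\hat\Delta\to\hat\Delta'$. If both pairs are standard, then $\sigma$ can be taken to satisfy Proposition 2.1(2).*

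*Proof.* Reduce modulo $p$ as in §4. By Lemma 4.2, the isomorphism $A'_k\cong A_k$ induces an isomorphism $\psi:X\to X'$ over $k$. Identify $X$ and $X'$ by $\psi$. Then (7) gives an isomorphism of $k[X]$-algebras
$$\operatorname{Mat}_{p^{d'}}H^0(Y,\mathcal D_\nu)\cong\operatorname{Mat}_{p^d}H^0(Y',\mathcal D'_{\nu'}).\tag{8}$$

Take $\Omega$, $x$ and $\sigma$ from Proposition 2.1, and identify the two resolutions over $\Omega$. Form $Z\to\operatorname{Spec}R$ as in (3). Apply flat base change to $\widehat{\mathcal O}_{X,x}$ in (7), and then apply (K) to the $y_i$. This gives
$$H^0(Z,\mathcal D_\nu)=H^0(Y,\mathcal D_\nu)\otimes_{k[X]}R,\qquad H^1(Z,\mathcal D_\nu)=0.\tag{9}$$
The same holds for $\mathcal D'_{\nu'}$.

The ring $R$ is complete local with algebraically closed residue field, so every Azumaya algebra over it splits. By (D3), $\mathcal D_0|_Z\cong\operatorname{Mat}_q(\mathcal O_Z)$. By (D1), there is therefore a vector bundle $E$ on $Z$ with
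$$\mathcal T_\nu|_Z\cong E^{\oplus q},\qquad\mathcal D_\nu|_Z\cong\mathcal End\,E.$$
It is rigid by (9). By Lemma 4.3, $p\mu(E)=\hat\nu$. By (2) and (6), $p\mu_i(E)$ is a nonnegative integer for every $i\in I_0$.

The primed data give in the same way a rigid bundle $E'$ on $Z$. It has $p\mu(E')=\sigma^{-1}\hat\nu'$, and all $p\mu_i(E')$ are nonnegative integers.

By (8) and (9), the bundles $E^{\oplus p^{d'}}$ and $E'^{\oplus p^d}$ have isomorphic endomorphism $R$-algebras. Proposition 3.2 now gives $\sigma^{-1}\hat\nu'\equiv w\hat\nu\pmod p$ for some $w\in\hat W$.

It follows that $\hat\lambda'-u\hat\lambda$ reduces to zero for some $u\in\hat W'\sigma$. By condition (e), $\hat\lambda'=u\hat\lambda$ over $\mathbb C$. ∎

**Proof of Theorem A.** The filtered $Z(\mathfrak g)$-algebra $U(\mathfrak g,e)$ depends only on the orbit of $e$ [GG]. This gives (3)⇒(2), and (2)⇒(1) is trivial.

Assume (1), and take $\sigma$ and $\tau$ from Propositions 5.1 and 2.1. An isomorphism $\mathfrak g\to\mathfrak g'$ inducing $\tau$ carries $\mathbb O$ to $\mathbb O'$. The relation $t'\sigma=\tau t$ gives $\sigma(\hat\lambda)=\widehat{\tau\lambda}$. Hence $\lambda'$ and $\tau\lambda$ have the same image under $j_0'$. This map is injective, so $W'\lambda'=W'\tau\lambda$. ∎

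**Proof of Corollary B.** Since $X\cong\bar X$, the filtered quantizations of $X$ are the algebras $U(\bar{\mathfrak g},\bar e)^\lambda$, by [ACET, Theorem 1.2]. Theorem A gives (1).

For (2), take the zero orbit, or the subregular orbit in a simply laced type. These pairs are standard, and the orbits are stable under all automorphisms.

For (3), an algebra isomorphism preserves centres, so $\mathfrak g$ and $\mathfrak g'$ have the same rank. It also matches central quotients, so the partners are isomorphic by (1). The first table shows that a pair is determined by its rank and its partner. The converse is clear. ∎

## 6. Proof of Theorem C

We use the following from [ACET, Theorem 1.1 and §§2.5–2.7].

- The group $\operatorname{PAut}(X)$ acts on the classical and quantum universal bases by changing the identification with $\mathbb C[X]$.
- Classifying maps are compatible with passing to associated graded algebras.
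- For reductive $\Gamma$, a family is a universal $\Gamma$-object exactly when its classifying map is a graded, respectively filtered, isomorphism onto the $\Gamma$-fixed subscheme of the universal base.

We also use an elementary fact.

**(∗)** If a morphism from an irreducible variety agrees at each point with one of finitely many given morphisms, then it equals one of them.

**Step 1: the action on the base.** Let $\gamma\in\operatorname{PAut}(X)$ act on the quantum base $\bar{\mathfrak h}^*/\bar W$. It does not change the underlying algebra of a quantization, so $U(\bar{\mathfrak g},\bar e)^{\gamma\lambda}\cong U(\bar{\mathfrak g},\bar e)^\lambda$ for all $\lambda$. By Theorem A and (∗), $\gamma$ acts as an element $\operatorname{out}(\gamma)\in\operatorname{Out}(\bar{\mathfrak g},\bar{\mathbb O})$.

This element is unique, because $\operatorname{Out}(\bar{\mathfrak g})$ acts faithfully on $\bar{\mathfrak h}^*/\bar W$. Its action is graded, so $\gamma$ acts on the classical base in the same way.

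Let $C\subset\operatorname{Aut}\bar{\mathfrak g}$ be the reductive group fixing the $\mathfrak{sl}_2$-triple of $\bar e$. By conjugacy of triples, $C$ surjects onto $\operatorname{Out}(\bar{\mathfrak g},\bar{\mathbb O})$. It acts on $U(\bar{\mathfrak g},\bar e)$ by filtered automorphisms, with its natural action on the centre. (Use the construction of [GG] with zero isotropic subspace.) Hence $\operatorname{out}$ is surjective. Taking preimages in $C$ shows that every subgroup of $\operatorname{Out}(\bar{\mathfrak g},\bar{\mathbb O})$ equals $\operatorname{out}(\Gamma)$ for some reductive $\Gamma$.

For a standard pair the classifying map of $U(\mathfrak g,e)$ is an isomorphism onto the whole base. This proves the first row of the theorem.

**Step 2: the classifying map.** Suppose the pair is non-standard and is not the 8-dimensional orbit of $G_2$. Then $\bar{\mathfrak g}$ has diagram $\hat\Delta$. Let $j:\mathfrak h^*/W\to\bar{\mathfrak h}^*/\bar W$ classify $U(\mathfrak g,e)$, so that
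$$U(\mathfrak g,e)^\lambda\cong U(\bar{\mathfrak g},\bar e)^{j(\lambda)}.$$

By Proposition 5.1 and (∗), $j$ is $j_0$ followed by a diagram automorphism. We can therefore identify the diagram of $\bar{\mathfrak g}$ with $\hat\Delta$ so that $j=j_0$. This places $\Gamma_0$ in $\operatorname{Out}(\bar{\mathfrak g})$. Since $j_0$ is graded, it also classifies $\mathbb C[S]$. By (1), each of the two universality statements is equivalent to
$$(\bar{\mathfrak h}^*/\bar W)^{\operatorname{out}(\Gamma)}=(\bar{\mathfrak h}^*/\bar W)^{\Gamma_0}.\tag{10}$$

**Step 3: the second and third rows.** In these cases $\bar{\mathbb O}$ is stable under all of $\operatorname{Out}(\bar{\mathfrak g})$. If this group has order two, then (10) says that $\operatorname{out}(\Gamma)=\Gamma_0$.

Otherwise $\bar{\mathfrak g}$ has type $D_4$, with basic invariants of degrees $2,4,4,6$. Choose them to span an $\mathfrak S_3$-stable space. By (1) for $G_2$, the generators of degrees 2 and 6 are fixed. By faithfulness, the two generators of degree 4 span the reflection representation of $\mathfrak S_3$.

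Thus the three subgroups of order two fix three distinct hyperplanes, while $\mathbb Z/3$ and $\mathfrak S_3$ fix the same plane. So (10) gives the stated conditions. Suitable groups $\Gamma$ exist by Step 1.

In particular, Slodowy's subgroup $\mathfrak S_3\subset C$ maps onto $\operatorname{Out}(\bar{\mathfrak g})$. This proves the conjecture of [ACET] in type $G_2$.

**Step 4: the last row.** For the 8-dimensional orbit of $G_2$, the group $\operatorname{Out}(\bar{\mathfrak g})$ is trivial. For $[n,n]$ with $n\ge5$ odd, the orbit $\bar{\mathbb O}$ is very even, so $\operatorname{Out}(\bar{\mathfrak g},\bar{\mathbb O})$ is trivial. In both cases every universal $\Gamma$-base has dimension $\operatorname{rk}\mathfrak g+1$, so it is not $\mathfrak h^*/W$.

It remains to treat $[3,3]$ in $C_3$. By triality, we may replace its partner by the orbit $[5,1,1,1]$ in $\mathfrak{so}_8$. Then $\operatorname{Out}(\bar{\mathfrak g},\bar{\mathbb O})=\mathrm O_8/\mathrm{SO}_8$, and the fixed subscheme of this group is defined by the Pfaffian. So a universal $\Gamma$-deformation with three-dimensional base has total space $\{\mathrm{Pf}=0\}\subset\bar S$.

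The element $\bar e$ has rank 4, so all its $6\times6$ sub-Pfaffians vanish. Hence $d\,\mathrm{Pf}$ vanishes at $\bar e$, and this hypersurface is singular. Since $S$ is smooth, $\mathbb C[S]$ is not a universal $\Gamma$-deformation. By [ACET, Theorem 1.1(2)], $U(\mathfrak g,e)$ is not a universal $\Gamma$-quantization. ∎
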